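\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\indic}{\mathbf 1}

\title[The regularity constant and fractal uncertainty]
{The regularity constant and\\ the fractal uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ahlfors--David regular measures on $\mathbb R$ of dimension $\delta$ satisfy a
fractal uncertainty principle with exponent $\frac12-\delta+\varepsilon$. For
$\delta\leq\frac12$ and large regularity constant $C_R$ we find the best
$\varepsilon$ up to a factor depending only on $\delta$: it is
$C_R^{-4(1-2\delta)/(\delta(1-\delta))}/\log C_R$. For $\delta>\frac12$ we show
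that the best exponent is exponentially small in a power of $C_R$; the previous
lower bound was doubly exponential. The results hold for two sets of different
dimensions and all nondegenerate $C^2$ phases. Along the way we obtain an additive
energy bound of optimal order for regular sets, and a proof of the
Bourgain--Dyatlov theorem which does not use the Beurling--Malliavin theorem.
\end{abstract}

\maketitle

\addtocounter{section}{1}

A bounded set $\Lambda\subset\mathbb R$ obeys the \emph{fractal uncertainty
principle} (FUP) with exponent $\beta$ if
\begin{equation}\label{e:fup}
\|\indic_{\Lambda(h)}\mathcal F_h\indic_{\Lambda(h)}\|_{L^2(\mathbb R)\to L^2(\mathbb R)}
=\mathcal O(h^\beta)\quad\text{as }h\to0 .
\end{equation}
Here $\Lambda(h)=\Lambda+[-h,h]$ and $\mathcal F_h$ is the unitary operator with
kernel $(2\pi h)^{-1/2}e^{-ixy/h}$. Suppose that $\Lambda$ is Ahlfors--David
regular of dimension $\delta\in(0,1)$ with constant $C_R$. Unitarity and a volume
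count give $\beta=\max(0,\frac12-\delta)$, and any gain over this value produces an
improved spectral gap for several open quantum systems. Dyatlov and
Jin~\cite{DJ18} asked how the gain depends on $\delta$ and $C_R$. The following is
known:
\begin{itemize}
\item For $\delta$ near $\frac12$, Dyatlov--Zahl~\cite{DZ} used additive energy to
get a gain quasipolynomial in $C_R$. Cladek--Tao~\cite{CT} improved it to a
negative power of $C_R$.
\item For $\delta\leq\frac12$, the main theorem of~\cite{DJ18} gives the gain
$(5C_R)^{-160/(\delta(1-\delta))}$. Backus--Leng--Tao~\cite{BLT} extended the
method to higher dimensions.
\item For $\delta>\frac12$, Bourgain--Dyatlov~\cite{BD18} proved that there is a
gain. Jin--Zhang~\cite{JZ} gave a lower bound of the form $\exp(-\exp(C_R^{C}))$.
\item Cantor sets constructed in~\cite[Proposition~3.17]{DJ17} and by
Kangabire~\cite{Ka} show that the gain can tend to zero as $C_R\to\infty$.
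\item Gains independent of $C_R$ are available in nonlinear situations: for limit
sets with $\delta\leq\frac12$ by Bourgain--Dyatlov~\cite{BD17}, and for nonlinear
phases with $\delta$ near $\frac12$ by Cohen--Dyatlov~\cite{CD}. These results do
not cover~\eqref{e:fup} for general regular sets.
\end{itemize}
In this paper we determine the order of the gain as a function of $C_R$ when
$\delta\leq\frac12$. In particular it is $1/\log C_R$ at $\delta=\frac12$. When
$\delta>\frac12$ we remove one exponential from the bound of~\cite{JZ}; the other
one cannot be removed.

\subsection{Statement of the results}

We work in the setting of~\cite[Theorem~1]{DJ18}.

\begin{defi}
Let $\mu_X$ be a finite measure supported on a nonempty compact set
$X\subset\mathbb R$. The pair $(X,\mu_X)$ is \textbf{$\delta$-regular} up to scale
$h$ with constant $C_R$ if
\begin{itemize}
\item $\mu_X(I)\leq C_R|I|^\delta$ for all intervals $I$ with $|I|\geq h$, and
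\item $\mu_X(I)\geq C_R^{-1}|I|^\delta$ for all intervals $I$ centered in $X$ with
$h\leq|I|\leq1$.
\end{itemize}
\end{defi}

Let $I_0,J_0$ be compact intervals, let $G\in C^1(I_0\times J_0;\mathbb C)$, and
let $\Phi\in C^2(I_0\times J_0;\mathbb R)$ satisfy $\partial^2_{xy}\Phi\neq0$
everywhere. For $X\subset I_0$, $Y\subset J_0$ put
$$
\mathcal B_hf(x)=\int_Y e^{i\Phi(x,y)/h}G(x,y)f(y)\,d\mu_Y(y).
$$
Let $\varepsilon_*=\varepsilon_*(\delta,\delta',C_R)$ be the supremum of the
numbers $\varepsilon$ with the following property: for all $I_0,J_0,\Phi,G$ there
is a constant $C_1$ such that
\begin{equation}\label{e:main}
\|\mathcal B_h\|_{L^2(\mu_Y)\to L^2(\mu_X)}\leq C_1h^\varepsilon
\end{equation}
whenever $0<h<1$ and $(X,\mu_X)$, $(Y,\mu_Y)$ are respectively $\delta$-regular
and $\delta'$-regular up to scale $h$ with constant $C_R$. In this notation
\cite[Theorem~1]{DJ18} reads
$$
\varepsilon_*\geq(5C_R)^{-80\left(\frac1{\delta(1-\delta)}+\frac1{\delta'(1-\delta')}\right)}.
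$$

\begin{theo}\label{t:main}
Let $0<\delta,\delta'<1$ and put
$$
\gamma:=\delta+\delta'-1,\qquad
M:=C_R^{2/\max(\delta(1-\delta),\,\delta'(1-\delta'))},\qquad
\kappa:=\frac{2(1-|\delta-\delta'|)}{(1-\delta)(1-\delta')}.
$$
There are $c,C,C_0>0$ depending only on $\delta,\delta'$ such that for all
$C_R\geq C_0$,
\begin{align}
c\,\frac{M^{2\gamma}}{\log M}\ \leq\ \varepsilon_*\ &\leq\
C\,\frac{M^{2\gamma}}{\log M}&&\text{if }\gamma\leq0,\label{e:sub}\\
\exp\big(-C_R^{\kappa}(\log C_R)^C\big)\ \leq\ \varepsilon_*-\frac\gamma2\ &\leq\
\exp(-cM^\gamma)&&\text{if }\gamma>0.\label{e:super}
\end{align}
\end{theo}

For the lower bound in~\eqref{e:sub}, only one of the two measures has to be
regular:

\begin{theo}\label{t:one}
Let $0<\delta,\delta'<1$, $\gamma\leq0$, $C_R\geq C_0$, and
$M':=C_R^{2/(\delta'(1-\delta'))}$. Assume that $(Y,\mu_Y)$ is $\delta'$-regular up
to scale $h$ with constant $C_R$, and that $\mu_X$ is a measure on $I_0$ with
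\begin{equation}\label{e:frost}
\mu_X(I_0)\leq C_X,\qquad \mu_X(I)\leq C_Xh^\delta\quad\text{for all intervals with }|I|=h .
\end{equation}
Then~\eqref{e:main} holds with $\varepsilon=c(M')^{2\gamma}/\log M'$. Here $c>0$
and $C_0$ depend only on $\delta,\delta'$, while $C_1$ depends also on
$C_R,C_X,I_0,J_0,\Phi,G$.
\end{theo}

\noindent\textbf{Remarks.}
1. If $\Lambda$ is $\delta$-regular with constant $C_R$, then~\eqref{e:fup} holds
for every $\beta<\frac12-\delta+\varepsilon_*(\delta,\delta,C_R)$. Indeed, Lebesgue
measure on $\Lambda(h)$ is at most $4C_Rh^{1-\delta}$ times the average of the
translates of $\mu_\Lambda$ by $t\in[-2h,2h]$, and~\eqref{e:main} applies to each
pair of translates. The same goes for general phases.

\noindent2. The function $\varepsilon_*$ is nonincreasing in $C_R$. Thus the lower
bounds hold for every $C_R\geq1$ once $C_R$ is replaced by $\max(C_R,C_0)$.

\noindent3. Theorem~\ref{t:main} gives the order of $\varepsilon_*$ for every pair
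of dimensions. For $\gamma>0$ it also shows that
$\log\log(1/(\varepsilon_*-\gamma/2))$ is comparable to $\log C_R$, but the two
powers of $C_R$ in~\eqref{e:super} do not match. When $\delta=\delta'$ they are
$\frac2{(1-\delta)^2}$ and $\frac{2(2\delta-1)}{\delta(1-\delta)}$, and we do not
know the correct one. We also do not track the dependence of $c,C,C_0$ on
$\delta,\delta'$.

\noindent4. The case $\gamma=0$ rests on Proposition~\ref{p:energy}, which improves
the trivial bound on the additive energy of a regular set by the factor
$h^{c/\log C_R}$. The order $1/\log C_R$ is optimal by~\cite[\S6.8.3]{DZ}. The
corresponding bound for sumsets was recently proved by Tyrrell~\cite{Ty}, who also
reports a forthcoming energy bound of Murphy with an extra factor
$\log\log\log C_R$.

\subsection{Ideas of the proof}

The example to keep in mind is the set $Y$ of numbers whose digits in base $M$ are
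at most $M^{\delta'}$, with its natural probability measure $\nu$. It alternates
between ranges of scales where it looks like an interval and ranges where it looks
like a point. In a sum of $p$ independent samples of $\nu$, each digit spreads by
the factor $\sqrt p$. Thus the sum has dimension about $\delta'+\log_M\sqrt p$. This
exceeds $1-\delta$ by $1/\log M$ when $p$ is a large multiple of $M^{-2\gamma}$, and
H\"older's inequality then suggests the exponent $1/(p\log M)$. Most of our work
consists in showing that no regular measure does worse.
\begin{itemize}
\item An iteration modeled on~\cite{DJ18} reduces~\eqref{e:main} to an estimate for
the linear phase on a single block of scales.
\item For $\gamma<0$ we bound $\int|\hat\nu|^p$. This is a sharp quantitative form
of the flattening of regular measures under convolution, for which see
Rossi--Shmerkin~\cite{RS}. Two frequencies where $|\hat\nu|$ is close to~1 can only
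differ at a scale where $\nu$ looks like a point. We count these scales using
entropy, and add up their contributions using orthogonality of martingale
differences.
\item For $\gamma=0$ we take $p=4$. Each transition between the two types of scales
adds a fixed amount of entropy to a sum of boundedly many samples. The scheme is
that of the inverse theorems of Hochman~\cite{Ho} and Shmerkin~\cite{Sh}. We run it
with the averaged entropy used by Varj\'u~\cite{Va}, which loses nothing at the
scales between transitions.
\item For $\gamma>0$ we need to bound a function with sparse spectrum by its values
on the holes of $X$. On the spectrum we approximate $e^{it\xi}$ by a rational
function, and we cancel the poles by an entire function $W$ of small exponential
type. Every translate of $W(D_x)f$ can then be read off from nearby values of $f$,
with an error which is small \emph{relative to $W(D_x)f$}. This replaces the
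Beurling--Malliavin theorem and the quasianalyticity argument of~\cite{BD18}.
\end{itemize}

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} collects facts on regular sets and entropy.
\item \S\ref{s:iter} contains the reduction to one block of scales.
\item \S\ref{s:one} proves Theorem~\ref{t:one}, and \S\ref{s:main} completes the
proof of Theorem~\ref{t:main}.
\item \S\ref{s:app} records the consequences for spectral gaps.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

Logarithms and entropies are in base 2. The letters $c,C$ denote positive constants
depending only on $\delta,\delta'$, and $C_*$ may depend on $C_R$ as well. Constants
$C_1$ may depend on all fixed parameters, but not on $h$, the sets, the measures,
or $f$. All of them may change from line to line. We assume that $C_R$ is large in
terms of $\delta,\delta'$ and put
$$
a:=2\log C_R,\qquad D:=(3C_R^2)^{1/(1-\delta')}.
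$$
We write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, and call the support of $\hat f$ the
spectrum of $f$.

\subsection{Regular sets and discretization}\label{s:tree}

\begin{lemm}\label{l:cover}
Let $(X,\mu_X)$ be $\delta$-regular up to scale $h$ with constant $C_R$.

1. If $h\leq r\leq1$ and $|I|\geq r$, then $X\cap I$ meets at most
$CC_R^2(|I|/r)^\delta$ intervals of any grid of step $r$.

2. There is $\ell=\ell(\delta,C_R)\leq\frac1{10}$, comparable to
$C_R^{-2/(1-\delta)}$, such that each interval $I$ with $h/\ell\leq|I|\leq1$
contains an interval of length $7\ell|I|$ disjoint from $X$.
\end{lemm}

\begin{proof}
1. Pick a point of $X\cap I$ in each grid interval which has one. The intervals of
length $r$ centered at these points have bounded overlap, have measure at least
$C_R^{-1}r^\delta$, and lie in an interval of length $2|I|$.

2. Let $N\geq2$ be the least integer with $CC_R^2N^\delta<N$ and put
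$\ell=1/(7N)$. Cut $I$ into $N$ equal parts and apply part~1.
\end{proof}

Let $\mathcal M(r)$ be the class of probability measures $\nu=\mu/\mu(\mathbb R)$,
where $(Y,\mu)$ is $\delta'$-regular up to scale $r$ with constant $C_R$ and
$Y\subset[0,D]$. Since $\mu(\mathbb R)\geq C_R^{-1}$, we have
\begin{equation}\label{e:nu-up}
\nu(I)\leq C_R^2|I|^{\delta'}\quad\text{for }\nu\in\mathcal M(r),\ |I|\geq r.
\end{equation}

We use the tree from~\cite[\S2.1 and Lemma~2.1]{DJ18}. Let $L\geq2$ and $K\geq1$ be
integers and let $(Y,\mu_Y)$ be $\delta'$-regular up to scale $L^{-K}$ with constant
$C_R$. Then there are finite families of intervals $V_0,\dots,V_K$ such that:
\begin{itemize}
\item the intervals of $V_k$ have positive measure and together carry all of $\mu_Y$;
\item they have length at most $DL^{-k}$ and mutual distances at least $L^{-k}$;
\item each interval of $V_{k+1}$ lies in exactly one interval of $V_k$, and is called
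a child of it.
\end{itemize}
Denote by $y_J$ the left endpoint of $J\in V_k$. An interval of length at most
$L^{-k}$ centered in $J$ meets no other member of $V_k$. Therefore, for $k<K$, the
image $\nu_J$ of $\mu_Y|_J/\mu_Y(J)$ under $y\mapsto L^k(y-y_J)$ belongs to
$\mathcal M(1/L)$.

\subsection{Entropy}\label{s:entropy}

Let $H$ denote Shannon entropy. For a bounded real random variable $Z$ and $r>0$
define, as in~\cite{Va},
$$
H(Z;r):=\int_0^1H(\lfloor Z/r+u\rfloor)\,du,\qquad e(Z;r):=H(Z;r)-H(Z;2r).
$$
For a positive integer $N$, the difference $H(Z;r)-H(Z;Nr)$ is the conditional
entropy of the cell of $Z$ in a grid of step $r$ given its cell in a coarser grid of
step $Nr$, averaged over shifts. In particular, with
$w(x):=\mathbb P(x\leq Z<x+r)$,
$$
e(Z;r)=\frac1{2r}\int\phi\big(w(x),w(x+r)\big)\,dx,\qquad
\phi(u,v):=u\log\frac{u+v}u+v\log\frac{u+v}v .
$$
The function $\phi$ is concave and $u+v-|u-v|\leq\phi(u,v)\leq2\sqrt{uv}$. Hence
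$e(Z;r)\in[0,1]$ is a concave, translation invariant function of the law of $Z$, and
\begin{gather}
e(Z+Z';r)\geq e(Z;r)\quad\text{if $Z,Z'$ are independent},\label{e:mono}\\
1-e(Z;r)\leq\frac1{2r}\int|w(x)-w(x+r)|\,dx.\label{e:tv}
\end{gather}
If $Z$ is integer valued, then $H(Z)=\sum_{j\geq0}e(Z;2^j)$.

\begin{lemm}\label{l:clt}
For each $\eta\in(0,1)$ there are positive integers $l_0,k$ with the following
property. If $e(Z;r)\geq\eta$ and $S_k$ is the sum of $k$ independent copies of $Z$,
then $e(S_k;2^lr)\geq1-\eta$ for $l=l_0,l_0+1$.
\end{lemm}

\begin{proof}
We may take $r=1$. Put $m(x)=\min(w(x-1),w(x))$. By Cauchy--Schwarz,
$$
\eta\leq\int\sqrt{w(x-1)w(x)}\,dx\leq\Big(2\int m\Big)^{1/2}.
$$
Thus $\int m\geq2b$ where $b:=\eta^2/4$. Every real number is at distance at least
$b/2$ from one of the intervals $[x-1,x)$, $[x+b,x+1)$. So for $Q_x=[x-1,x+1)$,
$$
\mathbb P(Z\in Q_x)\Var(Z\mid Z\in Q_x)\geq\tfrac14b^2\big(m(x)-\mathbb P(x\leq Z<x+b)\big).
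$$
The integral of the right side is at least $b^3/4$. Hence there is a grid of step 2
such that the variance of $Z$ given its cell has expectation at least $b^3/8$.

Condition on the cells of all $k$ summands, and let $\bar s,v^2$ be the conditional
mean and variance of $S_k$. Put $R=2^l$ and suppose that $v\geq R^2$. By the
Berry--Esseen theorem, the conditional distribution function of $S_k$ is within
$C/v$ of that of the Gaussian with the same mean and variance. So the integrand
in~\eqref{e:tv}, for the conditional law at scale $R$, is at most
$C/v+CR^2/v^2\leq C/v$. We use this for $|x-\bar s|\leq R^{1/3}v+2R$ and Chebyshev's
inequality for the other $x$. It follows that the conditional law has
$1-e(\,\cdot\,;R)\leq CR^{-2/3}$, with $C$ absolute.

Choose $l_0$ so that this is at most $\eta/2$. By Chebyshev's inequality we can then
choose $k=k(\eta)$ so that $v\geq4^{l_0+1}$ with probability at least $1-\eta/2$.
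Concavity of $e$ finishes the proof.
\end{proof}

\subsection{Two technical lemmas}

For a probability measure $\nu$ put
$\mathcal E_\nu f(\xi):=\int e^{i\xi y}f(y)\,d\nu(y)$. The first lemma is the
standard $TT^*$ argument.

\begin{lemm}\label{l:tt}
For $p\geq1$ and $R>0$,
$$
\int_{|\xi|\leq R}|\mathcal E_\nu f|^{2p}\,d\xi\leq
\|f\|_{L^2(\nu)}^{2p}\int_{|\xi|\leq2R}|\hat\nu|^p\,d\xi .
$$
\end{lemm}

\begin{proof}
On $[-R,R]$ the operator $\mathcal E_\nu\mathcal E_\nu^*$ is convolution with
$\indic_{[-2R,2R]}(\xi)\hat\nu(-\xi)$. By Young's inequality its norm from
$L^{(2p)'}$ to $L^{2p}$ is at most the $L^p$ norm of this function.
\end{proof}

\begin{lemm}\label{l:count}
Let $0<b_j\leq b_j'$ for $j=1,\dots,n$. If all distances between points of a
measurable set $Z\subset\mathbb R$ lie in $[0,1]\cup\bigcup_j[b_j,b_j']$, then $Z$
has Lebesgue measure at most $\prod_j(2b_j'/b_j)$.
\end{lemm}

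\begin{proof}
We induct on $n$. The claim is clear if $Z$ has diameter at most 1. Otherwise order
the intervals so that $b_n'$ is largest. Then $Z$ has diameter at most $b_n'$, so it
splits into at most $2b_n'/b_n$ pieces of diameter less than $b_n$. Each piece
satisfies the hypothesis with the $n$-th interval removed.
\end{proof}

\section{The iterative argument}\label{s:iter}

For a set $X$, an integer $L$, and an interval $I=[x_I,x_I+r]$, put
$$
X_I:=\{x\in[0,1]\colon\dist(x_I+rx,X)\leq r/L\}.
$$
The functions $F_J$ in the next proof, and the idea of controlling them together
with their derivatives, come from~\cite[\S3]{DJ18}.

\begin{prop}\label{p:iter}
Fix an integer $L\geq2$ and numbers $q\geq2$ and $\lambda,\rho,s>0$ such that
\begin{equation}\label{e:s}
\rho e^{3\theta}+L^{-1}<L^{-s},\qquad\theta:=2\lambda D/L.
\end{equation}
Let $(Y,\mu_Y)$ be $\delta'$-regular up to scale $h$ with constant $C_R$, and let
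$\mu_X$ satisfy~\eqref{e:frost} and be supported on a compact set $X\subset I_0$.
Assume that
\begin{equation}\label{e:local}
\Big(\int_{X_I}|\mathcal E_\nu f(\lambda'x)|^q\,dx\Big)^{1/q}\leq\rho\|f\|_{L^2(\nu)}
\end{equation}
whenever $Lh\leq|I|\leq1$, $\nu\in\mathcal M(1/L)$, $f\in L^2(\nu)$, and
$\lambda/2\leq|\lambda'|\leq2\lambda$. Then~\eqref{e:main} holds with
$\varepsilon=s-(1-\delta)/q$.
\end{prop}

\begin{proof}
1. Extend $\Phi$ and $G$ to a neighborhood of $I_0\times J_0$, keeping their
smoothness. After cutting $I_0\times J_0$ into finitely many rectangles, we may
assume that $X\subset I_1$, that $f$ vanishes outside $J_1$, and that
$\alpha/2\leq|\partial_{xy}^2\Phi|\leq2\alpha$ near the rectangle $I_1\times J_1$
for some $\alpha>0$.

Let $K$ be the largest integer with $L^{-K}\geq h$ and take the tree
of~\S\ref{s:tree}. Let $\mathcal D_k$ consist of the intervals $r_k[n,n+1]$,
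$n\in\mathbb Z$, which meet $X$, where $r_k:=\lambda hL^k/\alpha$. We fix a large
$k_0$ independent of $h$ and consider $k_0\leq k\leq K-k_0$. (If $K\leq2k_0$, then
$h$ is bounded below and the claim is trivial.) In this range $Lh\leq r_k\leq1$, and
the intervals of $\mathcal D_k$ and $V_k$ are as short as we wish. For $J\in V_k$ put
$$
F_J(x):=\frac1{\mu_Y(J)}\int_Je^{i(\Phi(x,y)-\Phi(x,y_J))/h}G(x,y)f(y)\,d\mu_Y(y),
$$
which is zero unless $J$ meets $J_1$. Define
$$
U_k:=\bigg(\sum_{J\in V_k}\mu_Y(J)
\Big(\sum_{I\in\mathcal D_{k-1}}|I|\,\big(\sup_I|F_J|\big)^q\Big)^{2/q}\bigg)^{1/2},
$$
and define $U_k'$ in the same way with $|I|\sup_I|F_J'|$ in place of $\sup_I|F_J|$.
We claim that
\begin{equation}\label{e:step}
U_k+U_k'\leq L^{-s}(U_{k+1}+U_{k+1}'),\qquad k_0\leq k<K-k_0.
\end{equation}

2. Fix $J\in V_k$ meeting $J_1$, and $I\in\mathcal D_k$. Let $J^n$ be the children of
$J$, let $p_n=\mu_Y(J^n)/\mu_Y(J)$, and let $I^m$ be the members of
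$\mathcal D_{k-1}$ inside $I$. Rescale $x$ so that $I=[0,1]$, and rescale $y$ as in
the definition of $\nu_J$. Let $y_n\in[0,D]$ be the rescaled left endpoint of $J^n$.
Then
$$
F_J=\sum_np_ne^{i\Psi_n}F_{J^n},\qquad
\Psi_n:=\big(\Phi(\,\cdot\,,y_{J^n})-\Phi(\,\cdot\,,y_J)\big)/h.
$$
Put $\lambda'=\lambda\,\partial^2_{xy}\Phi(x_I,y_J)/\alpha$. Since
$\partial^2_{xy}\Phi$ is uniformly continuous, in the rescaled variable we have
$|\Psi_n'-\lambda'y_n|\leq\eta$ on $[0,1]$, where $\eta\to0$ as $k_0\to\infty$. Thus
$$
F_J(x)=\sum_np_ne^{i\lambda'xy_n}H_n(x),\qquad
|H_n|=|F_{J^n}|,\quad|H_n'|\leq|F_{J^n}'|+\eta|F_{J^n}|.
$$

For any points $x_m\in I^m$ and numbers $c_n$ we have
\begin{equation}\label{e:matrix}
\Big(\frac1L\sum_m\Big|\sum_np_ne^{i\lambda'x_my_n}c_n\Big|^q\Big)^{1/q}
\leq\rho e^{2\theta}\Big(\sum_np_n|c_n|^2\Big)^{1/2}.
\end{equation}
To see this, write for $x\in I^m\subset X_I$ and $y\in J^n$
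$$
e^{i\lambda'x_my_n}=e^{i\lambda'xy}\,e^{i\lambda'(x_m-x)y_n}\,e^{i\lambda'x(y_n-y)}.
$$
In each of the last two factors the exponent is a function of $x$ times a function of
$y$, and the product of their sup norms is at most $\theta$. Expanding both factors in
power series and applying~\eqref{e:local} with $\nu=\nu_J$ to each term
gives~\eqref{e:matrix}.

Put $u=(\sum p_n\sup_I|F_{J^n}|^2)^{1/2}$ and
$u'=(\sum p_n\sup_I|F_{J^n}'|^2)^{1/2}$. We substitute
$H_n(x_m)=H_n(0)+\int_0^1\indic_{t\leq x_m}H_n'(t)\,dt$, apply~\eqref{e:matrix} for
each $t$, and maximize over the points $x_m$. This gives
$$
\Big(\frac1L\sum_m\big(\sup_{I^m}|F_J|\big)^q\Big)^{1/q}
\leq\rho e^{2\theta}(1+\eta)(u+u').
$$
Next, $L^{-1}F_J'=\sum p_ne^{i\lambda'xy_n}(i\lambda'y_nL^{-1}H_n+L^{-1}H_n')$ and
$|\lambda'y_n|/L\leq\theta$. We treat the first term as before and the second by
Cauchy--Schwarz:
$$
\Big(\frac1L\sum_m\big(|I^m|\sup_{I^m}|F_J'|\big)^q\Big)^{1/q}
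\leq(\theta\rho e^{2\theta}+L^{-1})(1+\eta)(u+u').
$$
Undo the rescaling. Take the $\ell^q$ norm in $I$ with weights $|I|$, and then the
$\ell^2$ norm in $J$ with weights $\mu_Y(J)$. As $q\geq2$, Minkowski's inequality
bounds the resulting norms of $u$ and $u'$ by $U_{k+1}$ and $U_{k+1}'$. For small
$\eta$, \eqref{e:step} now follows from~\eqref{e:s}.

3. For $J\in V_{K-k_0}$ we have $|J|\leq C_1h$, so
$|F_J|+|F_J'|\leq C_1\mu_Y(J)^{-1/2}\|f\|_{L^2(J,\mu_Y)}$. Hence
$U_{K-k_0}+U'_{K-k_0}\leq C_1\|f\|_{L^2(\mu_Y)}$, and~\eqref{e:step} gives
$U_{k_0}\leq C_1h^s\|f\|_{L^2(\mu_Y)}$. Finally,
$|\mathcal B_hf|\leq\sum_{J\in V_{k_0}}\mu_Y(J)|F_J|$, and
$\mu_X(I)\leq C_1h^{\delta-1}|I|$ for $I\in\mathcal D_{k_0-1}$. Therefore
$$
\|\mathcal B_hf\|_{L^2(\mu_X)}\leq C_1\|\mathcal B_hf\|_{L^q(\mu_X)}
\leq C_1h^{(\delta-1)/q}U_{k_0}.\qedhere
$$
\end{proof}

\begin{lemm}\label{l:moment}
Let $T\geq1$ be an integer, $p\geq1$, and $0<\sigma\leq1$. Assume that
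\begin{equation}\label{e:moment}
\int_{|\xi|\leq2^T}|\hat\nu|^p\,d\xi\leq2^{(1-\sigma)T-4}
\quad\text{for all }\nu\in\mathcal M(2^{-T}).
\end{equation}
Then for $\mu_X,\mu_Y$ as in Theorem~\ref{t:one}, \eqref{e:main} holds with
$$
\varepsilon=\frac1{2p}\Big(\sigma+\delta-1-\frac wT\Big),\qquad w:=\lceil\log(20Dp)\rceil.
$$
\end{lemm}

\begin{proof}
Take $X=I_0$, $q=2p$, $\lambda=2^{T-2}$, $L=2^{T+w}$. By Lemma~\ref{l:tt},
\eqref{e:local} holds with $\rho=2^{-(\sigma T+1)/q}\geq2^{-T}$. We have
$\theta\leq1/(20q)$ and $L^{-1}\leq\rho/(10q)$, so
$\rho e^{3\theta}+L^{-1}<2^{1/q}\rho=2^{-\sigma T/q}$. Thus~\eqref{e:s} holds with
$qs=\sigma T/(T+w)\geq\sigma-w/T$.
\end{proof}

\section{Proof of Theorem~\ref{t:one}}\label{s:one}

Throughout this section $P:=\log M'=a/(\delta'(1-\delta'))$.

\subsection{The case $\gamma<0$}

\begin{prop}\label{p:flat}
Let $\gamma<0$, $T=\lceil a^2\rceil$, and $p=4^g$ where
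$|\gamma|P\leq g\leq a/\delta'$. Then for all $\nu\in\mathcal M(2^{-T})$, with $C$
independent of $g$,
$$
\int_{|\xi|\leq2^T}|\hat\nu|^p\,d\xi\leq2^{(1-\delta'-g/P)T+Ca}.
$$
\end{prop}

\begin{proof}
We regard $y$ as a random variable with law $\nu$ and write $\|\cdot\|$ for the norm
of $L^2(\nu)$. For an integer $t\geq0$, let $E_t$ be the conditional expectation with
respect to the partition into half-open dyadic intervals of length $2^{-t}$, which we
call $t$-cells. Let $H(t)$ be the entropy of this partition. Put
$$
\tau(t):=\big\lfloor-\log\|y-E_ty\|\big\rfloor\in[t,\infty].
$$
The function $\tau$ is nondecreasing.

\smallskip
1. \emph{Two entropy bounds.} Write $\nu=\mu/\mu(\mathbb R)$ as in the definition of
$\mathcal M$, and let $t\leq T$. Each $t$-cell has $\mu$-measure at most
$C_R2^{-\delta't}$. By the lower regularity bound, at most
$3\mu(\mathbb R)C_R2^{\delta't}$ of them have positive measure. These two facts bound
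$H(t)$ from below and from above, and give
\begin{equation}\label{e:H-low}
H(t')-H(t)\geq\delta'(t'-t)-a-2,\qquad0\leq t\leq t'\leq T.
\end{equation}
On the other hand,
\begin{equation}\label{e:H-up}
H(t')-H(t)\leq4,\qquad t\leq t'\leq\tau(t).
\end{equation}
Indeed, given the $t$-cell of $y$, its $t'$-cell is determined by the integer
$N=\lfloor2^{t'}y\rfloor-\lfloor2^{t'}E_ty\rfloor$. We have $\mathbb E|N|\leq2$, and
comparison with the distribution $2^{-|n|}/3$ shows that $N$ has entropy at most
$\mathbb E|N|+\log3$.

\smallskip
2. \emph{Thin scales.} Put $g_0=\lfloor g/2\rfloor\geq ca$. Call $t$ \emph{thin} if
$\tau(t)\geq t+g_0$, and let $\Omega$ be the union of the intervals $[t,\tau(t)]$
over all thin $t$. Every subinterval of $\Omega$ of length at most $g_0$ is covered
by two of these intervals. So if $[t,t']\subset\Omega\cap[0,T]$ has integer
endpoints, then~\eqref{e:H-up} gives $H(t')-H(t)\leq8+8(t'-t)/g_0$. Comparing
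with~\eqref{e:H-low} we find first that $t'-t\leq Ca$, and then that
\begin{equation}\label{e:comp}
H(t')-H(t)\leq C,\qquad t'-t\leq a/\delta'+C.
\end{equation}

Let $[\alpha_j,\omega_j]$, $j=1,\dots,n$, be the components of $\Omega$ contained in
$[0,T]$, in increasing order, and put $z_j=\omega_j-\alpha_j$. Then
$n\leq T/g_0\leq Ca$. Since $H(t+1)-H(t)\leq1$, \eqref{e:H-low} and~\eqref{e:comp}
give
$$
\delta'T-a-2\leq H(T)-H(0)\leq T-\sum_jz_j+Cn .
$$
Thus $\sum z_j\leq(1-\delta')T+Ca$. From $z_j\leq a/\delta'+C$ and $g\leq a/\delta'$
we get $(z_j-g)_+\leq(1-g\delta'/a)z_j+C$. Therefore
\begin{equation}\label{e:budget}
\sum_j(z_j-g)_+\leq(1-\delta'-g/P)T+Ca.
\end{equation}

Let $t_j$ be the last thin integer in $[\alpha_j,\omega_j]$. Monotonicity of $\tau$
shows that $\tau(t_j)=\omega_j$ and that $\omega_j-g_0$ is thin. So
$t_j=\omega_j-g_0$. With the convention that $E_{t_{n+1}}$ is the identity,
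\begin{equation}\label{e:widths}
\|y-E_{t_j}y\|\geq2^{-\omega_j-1},\qquad\|y-E_{t_{j+1}}y\|\leq2^{-\omega_j-g_0}.
\end{equation}

\smallskip
3. \emph{Differences of large frequencies.} Put $u_\xi=e^{i\xi y}$ and
$$
\psi(\xi):=\Var u_\xi=1-|\hat\nu(\xi)|^2,\qquad
\rho_j(\xi):=\|(E_{t_{j+1}}-E_{t_j})u_\xi\|.
$$
By orthogonality $\sum_j\rho_j^2\leq\psi$, so
\begin{equation}\label{e:gauss}
|\hat\nu|^p\leq e^{-p\psi/2}\leq\exp\Big(-\frac12\sum_j(2^g\rho_j)^2\Big).
\end{equation}
Let $\Xi=\{|\xi|\leq2^T\colon\psi(\xi)\leq2T/p\}$. The complement of $\Xi$ contributes
at most $2^{T+1}e^{-T}\leq2$ to our integral. Take $\xi,\xi'\in\Xi$ and put
$\eta=\xi-\xi'$. We claim:
\begin{itemize}
\item[(a)] if $2^{t-1}<|\eta|\leq2^t$ with $t\geq1$, then $t$ is thin;
\item[(b)] if $|\eta|\leq2^{t_j}$, then
$|\eta|\leq C2^{\omega_j}(\rho_j(\xi)+\rho_j(\xi'))$.
\end{itemize}
Both rely on the following bound for variances conditioned on a $t$-cell $Q$:
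\begin{equation}\label{e:var}
\Var_Qu_\eta\geq\tfrac14\eta^2\Var_Qy\quad\text{when }|\eta|\leq2^t.
\end{equation}
It holds because $|u_\eta(y)-u_\eta(y')|\geq\frac12|\eta||y-y'|$ for $y,y'\in Q$.

For (a) we may assume $\tau(t)<\infty$. Since $u_\eta=u_\xi\overline{u_{\xi'}}$,
\eqref{e:var} gives
$$
2^{t-\tau(t)-3}\leq\|u_\eta-E_tu_\eta\|\leq\sqrt{\psi(\eta)}
\leq\sqrt{\psi(\xi)}+\sqrt{\psi(\xi')}\leq Ca2^{-g}.
$$
As $g\geq ca$ and $a$ is large, this forces $\tau(t)-t\geq g_0$.

For (b), write $E=E_{t_j}$ and $E'=E_{t_{j+1}}$. By~\eqref{e:widths} we have
$\|u_\eta-e^{i\eta E'y}\|\leq|\eta|2^{-\omega_j-g_0}$. Multiplication by
$e^{i\eta E'y}$ commutes with $E'$, so
$\|E'u_\xi-u_\eta E'u_{\xi'}\|\leq2|\eta|2^{-\omega_j-g_0}$. Hence
$$
\|Eu_\xi-u_\eta Eu_{\xi'}\|\leq\rho_j(\xi)+\rho_j(\xi')+2|\eta|2^{-\omega_j-g_0}.
$$
On each $t_j$-cell $Q$ the functions $Eu_\xi$ and $Eu_{\xi'}$ are constant. So the
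mean square of $Eu_\xi-u_\eta Eu_{\xi'}$ on $Q$ is at least
$|Eu_{\xi'}|^2\Var_Qu_\eta$. We have $\Var_Qy\leq4^{-t_j}$ and
$\mathbb E(1-|Eu_{\xi'}|^2)\leq\psi(\xi')$. Thus by~\eqref{e:var} and~\eqref{e:widths},
$$
\|Eu_\xi-u_\eta Eu_{\xi'}\|^2
\geq\frac{\eta^2}4\big(\|y-Ey\|^2-4^{-t_j}\psi(\xi')\big)
\geq\frac{\eta^2}4\,4^{-\omega_j}\Big(\frac14-2T4^{g_0-g}\Big).
$$
For large $a$, the last two displays give (b).

\smallskip
4. \emph{Counting.} For a vector $m=(m_1,\dots,m_n)$ of positive integers let
$$
Z_m:=\{\xi\in\Xi\colon m_j-1\leq2^g\rho_j(\xi)<m_j\text{ for all }j\}.
$$
By~\eqref{e:comp}, a thin integer which lies in none of the intervals
$[\alpha_j,t_j]$ is at least $T-Ca$. So by (a) and (b), all distances between points
of $Z_m$ lie in
$$
[0,1]\cup[2^{T-Ca},2^{T+1}]\cup\bigcup_j\,[2^{\alpha_j-1},Cm_j2^{\omega_j-g}],
$$
where empty intervals are omitted. By Lemma~\ref{l:count}, $Z_m$ has measure at most
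$2^{Ca}\prod_jCm_j2^{(z_j-g)_+}$. Summing over $m$ and using~\eqref{e:gauss}, we get
$$
\int_\Xi|\hat\nu|^p\,d\xi\leq
2^{Ca}\Big(C\sum_{l\geq1}le^{-(l-1)^2/2}\Big)^n\,2^{\sum_j(z_j-g)_+}.
$$
It remains to use $n\leq Ca$ and~\eqref{e:budget}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one} for $\gamma<0$]
Take $g=|\gamma|P+C_2$, with $C_2>0$ to be chosen. Since
$a/\delta'=(|\gamma|+\delta)P$, this value is allowed in Proposition~\ref{p:flat} once
$\delta P\geq C_2$. Then~\eqref{e:moment} holds with $\sigma=\delta'+g/P-C/P$, and in
Lemma~\ref{l:moment} we have $w/T\leq C/P$. These constants $C$ do not depend on
$C_2$. So we can fix $C_2=C_2(\delta,\delta')$ such that
$\sigma+\delta-1-w/T\geq1/P$. We obtain~\eqref{e:main} with $\varepsilon=1/(2pP)$,
where $p=4^{C_2}(M')^{-2\gamma}$.
\end{proof}

\subsection{The case $\gamma=0$}

For a finite set $A\subset\mathbb Z$, let $E(A)$ be the number of solutions of
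$n_1+n_2=n_3+n_4$ in $A$. We use the Balog--Szemer\'edi--Gowers theorem and the
Pl\"unnecke--Ruzsa inequality \cite[\S\S2.5, 6.5]{TV} in the following combined form.
If $E(A)=|A|^3/K$, then there is $A'\subset A$ whose $k$-fold sumsets satisfy
\begin{equation}\label{e:bsg}
|A'|\geq(2K)^{-C}|A|,\qquad|kA'|\leq(2K)^{Ck}|A'|\quad\text{for all }k\geq1,
\end{equation}
where $C$ is absolute.

\begin{prop}\label{p:energy}
For all integers $T\geq1$ and all $\nu\in\mathcal M(2^{-T})$,
$$
\nu^{\otimes4}\big\{|y_1+y_2-y_3-y_4|\leq2^{-T}\big\}\leq C_*2^{-(\delta'+c/a)T}.
$$
\end{prop}

\begin{proof}
Let $A$ be the set of integers $n$ with $\nu(2^{-T}[n,n+1))>0$, and write
$E(A)=|A|^3/K$. By Lemma~\ref{l:cover} and~\eqref{e:nu-up}, $|A|$ is within a factor
$C_*$ of $2^{\delta'T}$. By Cauchy--Schwarz, at most $7E(A)$ quadruples in $A$ satisfy
$|n_1+n_2-n_3-n_4|\leq3$. So the measure in question is at most $C_*2^{-\delta'T}/K$,
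and it suffices to show that
\begin{equation}\label{e:K}
\log(2K)\geq cT/a-C_*.
\end{equation}

Let $Z$ be uniform on the set $A'$ from~\eqref{e:bsg}, and put $e_j=e(Z;2^j)$. A
conditional entropy is at most the logarithm of the number of possible values. Thus
Lemma~\ref{l:cover} gives
\begin{equation}\label{e:window}
e_j+\dots+e_{j+N-1}\leq\delta'N+a+C,\qquad0\leq j\leq T,\quad N\geq1.
\end{equation}
Also,
\begin{equation}\label{e:total}
e_0+\dots+e_{T-1}=\log|A'|-H(Z;2^T)\geq\delta'T-C\log(2K)-C_*.
\end{equation}
Put $\eta=\frac14\min(\delta',1-\delta')$ and take $l_0,k$ from Lemma~\ref{l:clt}.
Call $j$ a \emph{transition} if $e_j\leq1-2\eta$ and $e_{j-l}\geq\eta$ for some
$l\in\{l_0,l_0+1\}$ with $l\leq j$. At a transition $e(S_k;2^j)\geq e_j+\eta$, and at
every other index $e(S_k;2^j)\geq e_j$ by~\eqref{e:mono}. Summing over $j$ gives
\begin{equation}\label{e:trans}
\eta\cdot\#\{\text{transitions}\}\leq H(S_k)-H(Z)\leq\log\frac{|kA'|}{|A'|}\leq C\log(2K).
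\end{equation}

Suppose that $j\leq T-l_0^2$, that $e_j\geq\eta$, and that there is no transition in
$(j,j+l_0^2+N]$. By induction, $e_{j'}>1-2\eta\geq\eta$ for each $j'$ in this interval
which can be reached from $j$ by steps $l_0$ and $l_0+1$. This includes every
$j'\geq j+l_0^2$ in the interval. Since $1-2\eta\geq\frac12(1+\delta')$,
\eqref{e:window} gives $N\leq Ca$. Thus every such $j$ is followed by a transition
within distance $Ca$.

By~\eqref{e:total}, the number of $j\leq T-l_0^2$ with $e_j\geq\eta$ is at least
$\frac12\delta'T-C\log(2K)-C_*$. The number of transitions is at least this number
divided by $Ca$. Together with~\eqref{e:trans} this proves~\eqref{e:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one} for $\gamma=0$]
Majorize $\indic_{[-2^T,2^T]}$ by a multiple of the Fej\'er kernel with spectrum
$[-2^{-T},2^{-T}]$. Then Proposition~\ref{p:energy} gives
$$
\int_{|\xi|\leq2^T}|\hat\nu|^4\,d\xi\leq C_*2^{(1-\delta'-c/a)T}.
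$$
For $T$ large in terms of $C_R$, Lemma~\ref{l:moment} applies with $p=4$,
$\sigma=\delta'+c/(2a)$, and $w/T\leq c/(4a)$. It gives~\eqref{e:main} with
$\varepsilon=c/(32a)$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Passing to the transpose of $\mathcal B_h$ shows that $\varepsilon_*$ is symmetric in
$\delta,\delta'$. We may therefore arrange that $M'=M$, and the lower bound
in~\eqref{e:sub} follows from Theorem~\ref{t:one}. It remains to prove the lower
bound in~\eqref{e:super} and the two upper bounds.

\subsection{Unique continuation for sparse spectra}

The next lemma takes the place of the unique continuation estimate
of~\cite[\S3]{BD18}. All constants in it are absolute.

\begin{lemm}\label{l:uc}
Let $0<\ell\leq\frac1{10}$, $R\geq10$, and $n\geq1$ satisfy
\begin{equation}\label{e:density}
C_3\,n\log(1/\ell)\leq\ell R,
\end{equation}
where $C_3$ is a large constant. Let $\Sigma\subset\mathbb R$ be a compact set whose
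intersection with each interval of length $R$ can be covered by at most $n$ unit
intervals. Let $U\subset\mathbb R$ have measure at least $\ell$ in each interval of
length 2. Then for every $f\in L^2(\mathbb R)$ with spectrum in $\Sigma$,
$$
\|f\|_{L^2(\mathbb R)}\leq R^{Cn\log(1/\ell)}\|f\|_{L^2(U+[-\ell,\ell])}.
$$
\end{lemm}

\begin{proof}
1. \emph{Rational approximation.} The set of $z\in\mathbb C$ with
$\dist(\operatorname{Re}z,\Sigma)\leq1$ and $|\operatorname{Im}z|\leq1$ is a finite
union of disjoint rectangles. Its positively oriented boundary $\Gamma$ is at distance
at least 1 from $\Sigma$. Cut $\Gamma$ into segments $\Gamma_j$ of length between
$\frac12$ and 1, with midpoints $z_j$. A unit interval contains
$\operatorname{Re}z_j$ for at most $C$ indices $j$. An interval of length $R$ does so
for at most $n_1$ indices, where $n_1\leq Cn$ is a positive integer.

For an integer $m\geq2$ and $|t|\leq1$ put
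$$
Q_t(\xi):=\frac1{2\pi i}\sum_j\int_{\Gamma_j}e^{itz}
\sum_{k=0}^{m-1}\frac{(z_j-z)^k}{(z_j-\xi)^{k+1}}\,dz .
$$
This is a rational function which vanishes at infinity and has poles of order at most
$m$ at the points $z_j$. If $\dist(\xi,\Gamma)\geq1$, the inner sum differs from
$1/(z-\xi)$ by at most $2^{-m}|z_j-\xi|^{-m}$. Summing over $j$ and using Cauchy's
formula, we get
\begin{equation}\label{e:Q}
|Q_t(\xi)-e^{it\xi}|\leq C2^{-m}\ \text{ on }\Sigma,\qquad
|Q_t(\xi)|\leq C\ \text{ for }|\operatorname{Im}\xi|=2.
\end{equation}

2. \emph{Clearing the poles.} We use the classical device of moving some zeros of a
sine. Put $\zeta_j=R(\lfloor\operatorname{Re}z_j/R\rfloor+i)$, so that
$|z_j-\zeta_j|\leq2R$, and
$$
W_0(\xi):=\sin^{2n_1}\!\big(\pi(\xi/R-i)\big)\prod_j\omega_j(\xi),
$$
where
$$
\omega_j(\xi):=1-\frac{(z_j-\zeta_j)^2}{(\xi-\zeta_j)^2}
=\frac{(\xi-z_j)(\xi+z_j-2\zeta_j)}{(\xi-\zeta_j)^2}.
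$$
Each zero of the sine equals $\zeta_j$ for at most $n_1$ indices. So $W_0$ is entire of
exponential type at most $2\pi n_1/R$, and it vanishes at every $z_j$.

In the strip $|\operatorname{Im}\xi|\leq2$ the modulus of the sine lies between 1 and
$C$, and $\sum_jR^2|\xi-\zeta_j|^{-2}\leq Cn$. Hence $|W_0|\leq e^{Cn}$ there. Now let
$\xi\in\Sigma$. The factors $\omega_j(\xi)$ with $|\xi-\zeta_j|\geq4R$ have product at
least $e^{-Cn}$ in modulus. There are at most $Cn$ other factors. Each of them is at
least $1/(16R)$ in modulus, since $|\xi-z_j|\geq1$ and $|\xi+z_j-2\zeta_j|\geq R$. So
$W:=W_0^m$ satisfies
\begin{equation}\label{e:W}
|W|\geq R^{-Cnm}\ \text{ on }\Sigma,\qquad
|W|\leq e^{Cnm}\ \text{ for }|\operatorname{Im}\xi|\leq2 .
\end{equation}

3. \emph{The estimate.} Choose $m\leq C\log(1/\ell)$ so that the error $C2^{-m}$
in~\eqref{e:Q} is at most $\sqrt\ell/4$. The function $Q_tW$ is entire, and
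by~\eqref{e:density} it has exponential type at most $\ell$. It is
$\mathcal O(1/|\xi|)$ at infinity in the strip. By the maximum principle it is bounded
by $e^{Cnm}$ on $\mathbb R$. By the Paley--Wiener theorem, the Fourier multiplier
$(Q_tW)(D_x)$ is convolution with a function supported in $[-\ell,\ell]$. Therefore
$$
\|(Q_tW)(D_x)f\|_{L^2(U)}\leq e^{Cnm}\|f\|_{L^2(U+[-\ell,\ell])}.
$$
Put $g=W(D_x)f$. By~\eqref{e:Q} and Plancherel's theorem, $g(\,\cdot+t)$ differs from
$(Q_tW)(D_x)f$ by at most $\frac14\sqrt\ell\,\|g\|_{L^2}$ in $L^2(\mathbb R)$. Thus for
$|t|\leq1$,
$$
\|g(\,\cdot+t)\|_{L^2(U)}\leq\tfrac14\sqrt\ell\,\|g\|_{L^2}
+e^{Cnm}\|f\|_{L^2(U+[-\ell,\ell])}.
$$
By Fubini's theorem,
$\int_{-1}^1\|g(\,\cdot+t)\|_{L^2(U)}^2\,dt\geq\ell\|g\|^2_{L^2}$. So for some $t$ the
left side is at least $\sqrt{\ell/2}\,\|g\|_{L^2}$, and the first term on the right
can be absorbed. Finally $\|f\|_{L^2}\leq R^{Cnm}\|g\|_{L^2}$ by~\eqref{e:W}.
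\end{proof}

\subsection{The lower bound for $\gamma>0$}

By symmetry assume that $\delta'\leq\delta$. Take $\ell$ from Lemma~\ref{l:cover} and
put
$$
R:=\big(C_5C_R^2\ell^{-1}\log(1/\ell)\big)^{1/(1-\delta')},\qquad
n:=C_4C_R^2R^{\delta'}.
$$
Here $C_4$ is a large constant and $C_5=C_3C_4$, so that~\eqref{e:density} holds. Let
$b^{-1/2}$ be the constant in the conclusion of Lemma~\ref{l:uc}. Then
\begin{equation}\label{e:b}
\log(1/b)\leq C\ell R\log R\leq C_R^\kappa(\log C_R)^C.
\end{equation}
Put $B:=C_6/(\ell b)$ with $C_6$ a large constant, and $\beta:=b/(4\log B)$.

Let $X$ be $\delta$-regular up to scale $h$ with constant $C_R$. We will show that for
every integer $L\geq2B$, \eqref{e:local} holds with
\begin{equation}\label{e:rho}
q=2,\qquad\lambda=L,\qquad\rho=C_*L^{-\delta'/2-\beta}.
\end{equation}
Then $\theta=2D$ does not depend on $L$, so each positive $s<\delta'/2+\beta$
satisfies~\eqref{e:s} for large $L$. Proposition~\ref{p:iter} gives
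$\varepsilon_*\geq\gamma/2+\beta$, and by~\eqref{e:b} this is the lower bound
in~\eqref{e:super}.

To prove~\eqref{e:rho} we follow the iteration of~\cite[\S3.4]{BD18}. Fix
$I,\nu,f,\lambda'$ as in~\eqref{e:local}, and let $Y\subset[0,D]$ be the regular set
underlying $\nu$. Take a Schwartz function $\chi$ with spectrum in $[-1,1]$ and
$|\chi|\geq1$ on $[0,1]$. Put $F_0(x)=\chi(x)\mathcal E_\nu f(\lambda'x)$. Then
$\widehat F_0(\xi)=\int\hat\chi(\xi-\lambda'y)f(y)\,d\nu(y)$, so by Cauchy--Schwarz
and~\eqref{e:nu-up},
$$
\|F_0\|_{L^2}\leq C_*L^{-\delta'/2}\|f\|_{L^2(\nu)}.
$$

Let $N$ be the largest integer with $B^N\leq L/2$, and let $0\leq j<N$. By
Lemma~\ref{l:cover}, each interval $B^{-j}[k,k+1]$, $k\in\mathbb Z$, contains an
interval of length $7\ell B^{-j}$ disjoint from $(X-x_I)/|I|$. Let $U_j$ be the union
of the middle sevenths of these intervals, and let $U_j'$ be its
$\ell B^{-j}$-neighborhood. Since $1/L\leq\ell B^{-j}$, we have
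$\dist(U_j',X_I)\geq\ell B^{-j}$.

Let $w_j$ be the convolution of the indicator function of the
$\frac12\ell B^{-j}$-neighborhood of $X_I$ with the Fej\'er kernel of integral 1 and
spectrum $[-B^{j+1},B^{j+1}]$. This kernel has mass at most $C/(\ell B)\leq b/8$ in
$\{|x|\geq\frac12\ell B^{-j}\}$. Hence
$$
0\leq w_j\leq1,\qquad w_j\geq1-b/8\ \text{ on }X_I,\qquad w_j\leq1/2\ \text{ on }U_j'.
$$
Define $F_{j+1}=w_jF_j$. By induction, $F_j$ has spectrum in
$\Sigma_j:=\lambda'Y+[-2B^j,2B^j]$. Lemma~\ref{l:cover} with
$r=2B^j/|\lambda'|\in[1/L,1]$ shows that $B^{-j}\Sigma_j$ satisfies the covering
hypothesis of Lemma~\ref{l:uc}. Applying the latter to $F_j(B^{-j}x)$ and $U=B^jU_j$,
we get $\|F_j\|^2_{L^2(U_j')}\geq b\|F_j\|_{L^2}^2$. Therefore
$\|F_{j+1}\|_{L^2}\leq(1-3b/8)\|F_j\|_{L^2}$, and
$$
\|F_0\|_{L^2(X_I)}\leq(1-b/8)^{-N}\|F_N\|_{L^2}\leq(1-b/4)^N\|F_0\|_{L^2}
\leq CL^{-\beta}\|F_0\|_{L^2}.
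$$
This proves~\eqref{e:rho}.

\subsection{The upper bounds}

We use Cantor sets with consecutive digits, as in~\cite{DJ17,Ka}, adjusted to have
exactly the prescribed dimensions. Let $m$ be a large integer. For $j=1,2,\dots$ let
$2n_j+1$ be one of the two odd integers enclosing $m^\delta$, chosen successively so
that
$$
\tfrac12m^{j\delta}\leq(2n_1+1)\cdots(2n_j+1)\leq2m^{j\delta}.
$$
Define $n_j'$ in the same way from $\delta'$. For $h=m^{-k}$ put
$$
X=\Big\{\sum_{j=1}^kx_jm^{-j}\colon x_j\in\mathbb Z,\ |x_j|\leq n_j\Big\},\qquad
Y=\Big\{\sum_{j=1}^ky_jm^{-j}\colon y_j\in\mathbb Z,\ |y_j|\leq n_j'\Big\}.
$$
Let $I$ be centered in $X$ with $|I|=um^{-j}$, where $1\leq u\leq m$ and
$1\leq j\leq k$. The proportion of $X$ lying in $I$ is comparable to
$m^{-j\delta}\min(u,m^\delta)$, which is between $|I|^\delta$ and
$m^{\delta(1-\delta)}|I|^\delta$. So the uniform measure on $X$ of total mass
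$m^{-\delta(1-\delta)/2}$ is $\delta$-regular up to scale $h$ with constant
$Cm^{\delta(1-\delta)/2}$. The same holds for $Y$ with $\delta'$. We take
$m=\lfloor cM\rfloor$, so that both constants are at most $C_R$.

From now on we normalize both measures to have mass 1. This changes the norm of
$\mathcal B_h$ by a factor independent of $k$. Take $\Phi=2\pi xy$, $G=1$, and
$f(y)=\prod_j\varphi_j(y_j)$, where $\varphi_j$ is supported in $[-n_j',n_j']$. Then
$$
\mathcal B_hf(x)=\frac1{|Y|}\prod_{j=1}^kP_j(\vartheta_j),\qquad
P_j(\vartheta):=\sum_{n\in\mathbb Z}\varphi_j(n)e^{2\pi in\vartheta},
$$
where $\vartheta_j\equiv m^{k-j}x\pmod 1$ is given by $\vartheta_0=0$ and
$\vartheta_j=(x_{k+1-j}+\vartheta_{j-1})/m$. Note that
$|\vartheta_j|\leq m^{\delta-1}$.

If $\gamma<0$, take $f=1$. Then $P_j(\vartheta_j)\geq(2n_j'+1)(1-Cm^{2\gamma})$, so
$\|\mathcal B_h\|\geq(1-Cm^{2\gamma})^k$. If $\gamma=0$, let $\varphi_j$ be the
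indicator function of $\{|n|\leq m^{\delta'}/10\}$. Then
$P_j(\vartheta_j)\geq c(2n_j'+1)$, so $\|\mathcal B_h\|\geq c^k$. Letting $k\to\infty$
gives the upper bound in~\eqref{e:sub}.

If $\gamma>0$, let $w$ be the least odd integer above $4m^{1-\delta}$ and put
$l=\lfloor m^{\delta'}/(2w)\rfloor\geq cm^\gamma$. Choose $\varphi_j=\varphi$ so that
$$
P_j(\vartheta)=\Big(\frac{\sin\pi w\vartheta}{w\sin\pi\vartheta}\Big)^l .
$$
This trigonometric polynomial has degree at most $m^{\delta'}/4\leq n_j'$. By
Parseval's identity, the sum of $|P_j((n+\vartheta)/m)|^2$ over $n$ modulo $m$ equals
$m\|\varphi\|_{\ell^2}^2$ for every $\vartheta$. Taking $\vartheta=0$ shows that this
number is at least 1. If $|\vartheta|\leq1$ and $n$ is not congruent to an allowed
value of the digit $x_{k+1-j}$, then $(n+\vartheta)/m$ is at distance at least
$m^{\delta-1}/4$ from $\mathbb Z$. The corresponding term is then at most $4^{-l}$.
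Summing successively over $x_1,x_2,\dots,x_k$, we obtain
$$
\sum_{x\in X}\prod_j|P_j(\vartheta_j)|^2\geq\big((1-m4^{-l})\,m\|\varphi\|_{\ell^2}^2\big)^k.
$$
Since $\|f\|^2=\|\varphi\|_{\ell^2}^{2k}/|Y|$, it follows that
$$
\|\mathcal B_h\|^2\geq\frac{m^k}{|X||Y|}(1-m4^{-l})^k\geq\frac{h^\gamma}4(1-m4^{-l})^k .
$$
This gives the upper bound in~\eqref{e:super} and completes the proof of
Theorem~\ref{t:main}.

\section{Application: spectral gaps}\label{s:app}

The deduction of spectral gaps in~\cite[\S4 and \S\S5.1--5.3]{DJ18} uses the main
theorem of that paper only through the estimate~\eqref{e:main}. It therefore applies
with any exponent below $\varepsilon_*$. We state the consequences in the cases of
most interest.

\begin{theo}\label{t:gap}
1. Consider a convex co-compact hyperbolic surface whose Patterson--Sullivan measure
is $\delta$-regular with constant $C_R\geq1$, where $\frac12<\delta<1$. Then the
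meromorphic continuation of $(-\Delta-\frac14-\lambda^2)^{-1}$ has finitely many poles
in $\{\operatorname{Im}\lambda>-\beta\}$, where
$$
\beta=\exp\big(-CC_R^{3/(1-\delta)^2}\big).
$$

2. Let $B_N$, $N\in m\mathbb Z$, be an open quantum baker's map as
in~\cite[\S5]{DJ18}, with base $m$ and an alphabet of size $m^\delta$. Then the upper
limit as $N\to\infty$ of the spectral radius of $B_N$ is at most $m^{-\beta}$, where
$\beta=c/\log m$ if $\delta=\frac12$, and $\beta=\exp(-m^C)$ if $\frac12<\delta<1$.

In both parts $c,C$ depend only on $\delta$.
\end{theo}

\begin{proof}
1. By Theorem~\ref{t:main} and Remarks~1--2, the Lebesgue measure FUP with phase
$2\ln|x-y|$ holds with exponent $\beta$, uniformly for all pairs of rotations of the
$h$-neighborhood of the limit set. As shown in the proof of~\cite[Theorem~2]{DJ18},
this and~\cite[Theorem~3]{DZ} give a gap of size $\beta$.

2. By~\cite[\S5.2]{DJ18}, the discrete Cantor sets attached to $B_N$ are
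$\delta$-regular with constant $8m^{3\delta}$. By~\cite[\S\S5.1, 5.3]{DJ18}, the
conclusion holds for each positive
$\beta<\frac12-\delta+\varepsilon_*(\delta,\delta,8m^{3\delta})$. Now apply
Theorem~\ref{t:main} and Remark~2.
\end{proof}

Part~1 improves the doubly exponential gap of~\cite{JZ}. Bounds of the type in
part~2 were obtained in~\cite{DJ17} for $N$ a power of $m$.

\begin{thebibliography}{BD18}

\bibitem[BLT]{BLT} A.~Backus, J.~Leng, and Z.~Tao,
\emph{The fractal uncertainty principle via Dolgopyat's method in higher dimensions},
Anal. PDE \textbf{18} (2025), 1769--1804.

\bibitem[BD17]{BD17} J.~Bourgain and S.~Dyatlov,
\emph{Fourier dimension and spectral gaps for hyperbolic surfaces},
Geom. Funct. Anal. \textbf{27} (2017), 744--771.

\bibitem[BD18]{BD18} J.~Bourgain and S.~Dyatlov,
\emph{Spectral gaps without the pressure condition},
Ann. of Math. \textbf{187} (2018), 825--867.

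\bibitem[CT]{CT} L.~Cladek and T.~Tao,
\emph{Additive energy of regular measures in one and higher dimensions, and the
fractal uncertainty principle}, Ars Inven. Anal. (2021), arXiv:2012.02747.

\bibitem[CD]{CD} A.~Cohen and S.~Dyatlov,
\emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.

\bibitem[DJ17]{DJ17} S.~Dyatlov and L.~Jin,
\emph{Resonances for open quantum maps and a fractal uncertainty principle},
Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem[DJ18]{DJ18} S.~Dyatlov and L.~Jin,
\emph{Dolgopyat's method and the fractal uncertainty principle},
Anal. PDE \textbf{11} (2018), 1457--1485.

\bibitem[DZ]{DZ} S.~Dyatlov and J.~Zahl,
\emph{Spectral gaps, additive energy, and a fractal uncertainty principle},
Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem[Ho]{Ho} M.~Hochman,
\emph{On self-similar sets with overlaps and inverse theorems for entropy},
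Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem[JZ]{JZ} L.~Jin and R.~Zhang,
\emph{Fractal uncertainty principle with explicit exponent},
Math. Ann. \textbf{376} (2020), 1031--1057.

\bibitem[Ka]{Ka} A.~Kangabire,
\emph{Bounds on the fractal uncertainty exponent and a spectral gap}, preprint.

\bibitem[RS]{RS} E.~Rossi and P.~Shmerkin,
\emph{On measures that improve $L^q$ dimension under convolution},
Rev. Mat. Iberoam. \textbf{36} (2020), 2217--2236.

\bibitem[Sh]{Sh} P.~Shmerkin,
\emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$
norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem[TV]{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics},
Cambridge University Press, 2006.

\bibitem[Ty]{Ty} F.~Tyrrell, \emph{Sumsets of Ahlfors--David regular sets},
arXiv:2609.19299.

\bibitem[Va]{Va} P.~Varj\'u,
\emph{Absolute continuity of Bernoulli convolutions for algebraic parameters},
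J. Amer. Math. Soc. \textbf{32} (2019), 351--397.

\end{thebibliography}

\end{document}
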